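\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\B}{\operatorname{B}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\ot}{\otimes}
\newcommand{\io}{\iota}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\Delta}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\te}{\theta}
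\newcommand{\Mh}{\hat{M}}
\newcommand{\deh}{\hat{\Delta}}
\newcommand{\Ztil}{\tilde{Z}}

\numberwithin{equation}{section}
{\theoremstyle{definition}\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\renewcommand{\theenumi}{\alph{enumi}}
\renewcommand{\labelenumi}{\theenumi)}

\begin{document}
\title[Strictly outer actions on injective factors]{Strictly outer actions of
extensions and kernels of locally compact groups on injective factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}\noindent
We show that a cocycle bicrossed product of two locally compact groups acts
strictly outerly on the hyperfinite II$_1$ factor if and only if it is
co-amenable and has a trivial scaling group. Every co-amenable cocycle
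bicrossed product has a minimal action with an invariant state on the injective
III$_1$ factor, and we give necessary and sufficient conditions for the types
II$_\infty$ and III$_\lambda$, $0<\lambda<1$. The actions are constructed from
Poisson processes. By the same method we realize every class in $H^3(G,\T)$,
for every locally compact group $G$, as the obstruction of a strictly outer
$G$-kernel on the hyperfinite II$_1$ factor.
\end{abstract}

\maketitle

\section{Introduction}

The hyperfinite II$_1$ factor $\cR$ is the smallest infinite dimensional
factor, and yet every locally compact (l.c.)\ group acts on it in such a way
that $\cR$ is irreducible in the crossed product \cite{V2}. Such actions are
called \emph{strictly outer}. The work of Enock and Nest \cite{EN} on
inclusions of depth~2 makes it natural to ask for the same kind of action of a
l.c.\ quantum group in the sense of Kustermans and Vaes \cite{KV}.

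If any factor is allowed, Vaes \cite{V2} gave a complete answer. Every l.c.\
quantum group acts strictly outerly on a free Araki-Woods factor, with an
invariant state, and it acts strictly outerly on a II$_1$ factor exactly when
its scaling group is trivial. For injective factors he found one more
restriction: the quantum group has to be \emph{co-amenable}, by which we mean
that its dual has an invariant mean. So there are two necessary conditions for
a strictly outer action on $\cR$, and one would like to know when they are
sufficient.

They are sufficient for finite quantum groups by Yamanouchi \cite{Y}, and for
compact ones by \cite{V2}. In the compact case, the action is moreover unique
\cite{MT}. For a discrete quantum group, they are sufficient as soon as there
is a faithful corepresentation in $\cR$ \cite{V2}.

The main general source of quantum groups that are neither compact nor discrete
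is the extension theory of Vaes and Vainerman \cite{VV}, see also
\cite{BSV1,BSV2}. A matched pair of l.c.\ groups $G_1,G_2 \subset G$ and a pair
of cocycles give rise to a \emph{cocycle bicrossed product}. These are the cleft
extensions built from a l.c.\ group and the dual of a l.c.\ group. For finite
groups, their actions were studied in detail by Izumi and Kosaki \cite{IK}.
When the cocycles are trivial and $G_2$ is amenable, a strictly outer action on
the injective factor $G_2 \ltimes \cR$ is obtained in \cite{V2}, using
\cite{BV}. Unless $G_2$ is discrete, that factor is infinite and the action has
no invariant normal state.

Below, we settle the question for all cocycle bicrossed products. We prove that
\emph{every co-amenable cocycle bicrossed product has a minimal action on an
injective factor that leaves invariant a faithful normal state}. We deduce that
\emph{it acts strictly outerly on $\cR$ if and only if its scaling group is
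trivial}, and that the restrictions of \cite{V2} for the types II$_\infty$ and
III$_\lambda$, $0<\lambda<1$, are also the only ones for injective factors. The
groups $G$ and $G_1$ need not be amenable or unimodular, and the quantum group
need not be semi-regular.

Behind the cocycles of a matched pair there is a $3$-cocycle of $G$, see
\cite{BSV2}. This leads to a problem about ordinary groups. A Borel
homomorphism from $G$ to the outer automorphism group of a factor has an
obstruction in $H^3(G,\T)$, see Sutherland \cite{Su}. That all obstructions
occur on $\cR$ was shown by Connes \cite{C2} for cyclic groups and by Jones
\cite{J} for countable groups. The realization problem for compact groups was
recently studied by Nishihara \cite{N}. We prove that \emph{for every l.c.\
group $G$, every class in $H^3(G,\T)$ is the obstruction of a strictly outer
$G$-kernel on $\cR$}.

Both constructions use a Poisson process to replace a continuous space by a
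random countable set. On a countable set every cocycle is a coboundary. No
primitive is invariant under the group, but the primitives form a torsor under a
compact group, and its Haar measure is invariant. Killing a $3$-cocycle by an
abelian extension is the idea of \cite{J}. Moving the root of a point process is
the standard way of attaching a countable groupoid to it, see e.g.\ \cite{AM}.
What is specific to our construction is that the process has infinite intensity
and that finitely many of its labels may be changed. This gives an invariant
state even when $G/G_1$ has no invariant measure. The passage from an invariant
state to factors of a given type follows \cite{V2}.

We do not answer the question for arbitrary co-amenable quantum groups. By
Proposition 7.4 in \cite{V2}, a positive answer for $SU_q(2)$ would produce
irreducible subfactors of $\cR$ of every index greater than $4$, against a
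conjecture of Popa \cite{P}. Our method says nothing about these
$q$-deformations. Nor do we discuss uniqueness, for which we refer to
\cite{MT} and, for flows, to the recent work of Houdayer and Marrakchi
\cite{HM}.

\section{Preliminaries}

Groups are second countable and von Neumann algebras have a separable predual.
We write $\ot$ for the von Neumann algebraic tensor product and $\cR_\infty$ for
the injective factor of type III$_1$. We use the uniqueness of the injective
factors of type II and III$_\lambda$, $0 < \lambda \leq 1$ \cite{C1,H}. For a
measure space $X$, we denote by $L^0(X)$ the Polish group of classes of
measurable functions $X \to \T$.

Let $(M,\de)$ be a l.c.\ quantum group, with dual $(\Mh,\deh)$, unitary antipode
$R$ and scaling group $(\tau_t)$, see \cite{KV}. An \emph{action} on $N$ is a
faithful normal unital $^*$-homomorphism $\al : N \to M \ot N$ with
$(\de \ot \io)\al = (\io \ot \al)\al$. Its fixed point algebra is denoted by
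$N^\al$. A state $\om$ is \emph{invariant} if $(\io \ot \om)\al = \om(\cdot)1$.

\begin{definition}
An action $\al$ on a factor $N$ is \emph{strictly outer} if
$\al(N)' \cap (M \ltimes N) = \C$. It is \emph{faithful} if the slices
$(\io \ot \mu)\al(x)$, $x \in N$, $\mu \in N_*$, generate $M$, and it is
\emph{minimal} if it is faithful and $(N^\al)' \cap N = \C$.
\end{definition}

Minimal actions are strictly outer (\cite{V1}, Proposition 6.2). If $H$ is the
$L^2$-space of $(M,\de)$, strict outerness is equivalent to
\begin{equation}\label{eq.outer}
\al(N)' \cap (\B(H) \ot N) = M' \ot 1 \; ,
\end{equation}
see \cite{V2}, Proposition 2.7. A right action $N \to N \ot M$ gives, by means
of $R$, a left action on the opposite algebra. This preserves minimality and the
existence of an invariant state, so we may construct right actions when it is
convenient.

A unitary $u \in M$ is \emph{group-like} if $\de(u) = u \ot u$. The set of
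$t \in \R$ for which $\tau_t$ is implemented by a group-like unitary is denoted
by $T(M,\de)$. The following restrictions are Proposition 6.2 and Theorem 3.5 in
\cite{V2}.

\begin{theorem}[Vaes]\label{thm.vaes}
Suppose that $(M,\de)$ acts strictly outerly on a factor $N$.
\begin{enumerate}
\item If $N$ is injective, $(\Mh,\deh)$ has an invariant mean.
\item Connes' invariant $T(N)$ is contained in $T(M,\de)$.
\item If $N$ is of type II$_\infty$, then $(\tau_t)$ is implemented by a
one-parameter group of group-like unitaries.
\item If $N$ is of type II$_1$, then $(\tau_t)$ is trivial.
\end{enumerate}
\end{theorem}

A \emph{matched pair} consists of closed subgroups $G_1,G_2$ of a l.c.\ group
$G$ such that $G_1 \cap G_2 = \{e\}$ and $G_1G_2$ is conull. The product map
$G_1 \times G_2 \to G$ then preserves the Haar measure class \cite{BSV1}. We put
$$X = G/G_2 \quad\text{and}\quad Y = G/G_1 \; ,$$
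with base points $c_o$ and $r_o$. As measure spaces, $X$ is identified with
$G_1$ through $g \mapsto gc_o$, and $Y$ with $G_2$. For $s \in G_2$ and almost
every $g \in G_1$, we can write
$$s g' = g s' \quad\text{with}\quad g' \in G_1 \; , \; s' \in G_2 \; .$$
Here $g \mapsto g'$ is the translation by $s^{-1}$ on $X$.

We recall the \emph{cocycle bicrossed products} of \cite{VV,BSV2}, up to the
choice of sides. The algebra $M$ is a cocycle crossed product of
$L^\infty(G_1)$ by $G_2$. So it is generated by $L^\infty(G_1)$ and a Borel
family of unitaries $(\lambda_s)_{s \in G_2}$ with
$$\lambda_e = 1 \; , \quad (\lambda_s F \lambda_s^*)(g) = F(g') \; , \quad
\lambda_s \lambda_t = u(s,t) \lambda_{st} \; , \quad u(s,t) \in L^0(G_1) \; .$$
By \cite{M}, we may assume these relations for all $s,t$. Define
$L_s \in L^\infty(G_1) \ot M$ by $L_s(g) = \lambda_{s'}$ and put
$\Lambda_s = L_s (\lambda_s \ot 1)$. The comultiplication is given by
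\begin{equation}\label{eq.delta}
\de(F)(g,h) = F(gh) \quad\text{and}\quad \de(\lambda_s) = v(s) \Lambda_s \; ,
\quad v(s) \in L^0(G_1 \times G_1) \; .
\end{equation}
The $s$ for which $\de(\lambda_s)$ has this form constitute a conull subgroup.
So \eqref{eq.delta} holds for all $s$. The dual $\Mh$ contains $L^\infty(G_2)$,
compatibly with the comultiplications. If $u$ and $v$ are trivial, we have the
ordinary bicrossed product.

We need a homogeneous form of $u$ and $v$. We call the cosets $r \in Y$
\emph{rows} and the cosets $c \in X$ \emph{columns}. Every row $r$ meets almost
every column $c$ in exactly one element $\langle r,c \rangle \in G$. Put
$$s_c(r,r') = \langle r,c \rangle^{-1} \langle r',c \rangle \in G_2
\quad\text{and}\quad
g_r(c,c') = \langle r,c \rangle^{-1} \langle r,c' \rangle \in G_1 \; .$$
If $s = s_c(r,r')$ and $g = g_r(c,c')$, then $s' = s_{c'}(r,r')$ and
$g' = g_{r'}(c,c')$. For all rows $r,r',r''$, we define
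$\cU(r,r',r'') \in L^0(X^2)$ and $\cV(r,r') \in L^0(X^3)$ by
\begin{align*}
\cU(r,r',r'')(c,c') &= u\bigl(s_c(r,r'),s_c(r',r'')\bigr)\bigl(g_r(c,c')\bigr)\; ,\\
\cV(r,r')(c,c',c'') &= v\bigl(s_c(r,r')\bigr)\bigl(g_r(c,c'),g_r(c',c'')\bigr)\; .
\end{align*}
These are Borel maps on $Y^3$ and $Y^2$, equivariant for the diagonal actions of
$G$.

For a family $F = (F_{i_0 \cdots i_p})$ in $L^0(X^{q+1})$, indexed by tuples in
any set, we have two commuting differentials
$$(dF)_{i_0 \cdots i_{p+1}} = \prod_k
\bigl(F_{i_0 \cdots \hat{\imath}_k \cdots i_{p+1}}\bigr)^{(-1)^k} \; , \qquad
(\partial F)(c_0,\ldots,c_{q+1}) = \prod_k
F(c_0,\ldots,\hat{c}_k,\ldots,c_{q+1})^{(-1)^k} \; .$$
We call $F$ \emph{normalized} if it equals $1$ whenever two consecutive indices
coincide. Both complexes are exact in positive degree: if $dF = 1$, then
$F = d(F_{o \, \cdot \cdots \cdot})$ for any index $o$, and if $\partial F = 1$,
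then $F = \partial F(c_*,\cdot,\ldots,\cdot)$ for almost every $c_*$. In
$L^0(X)$, the kernel of $\partial$ consists of the constants.

\begin{lemma}\label{lem.kac}
Viewed as families indexed by rows, $\cU$ and $\cV$ are normalized and satisfy
$$d\cU = 1 \; , \qquad d\cV \cdot \partial\cU = 1 \; , \qquad
\partial\cV = 1 \; .$$
\end{lemma}
\begin{proof}
Normalization follows from $\lambda_e = 1$, and $d\cU = 1$ from the
associativity of the product $\lambda_s\lambda_t\lambda_w$. Next,
$$\Lambda_s \Lambda_t = u(s,t)(g) \; u(s',t')(h) \; \Lambda_{st} \; ,$$
where $(g,h)$ is the variable in $G_1 \times G_1$ and $t'$ is computed at $g'$.
In homogeneous coordinates, the coefficient is $\cU(c,c')\,\cU(c',c'')$. Since
$\de(u(s,t))$ is $\cU(c,c'')$, the equality
$\de(\lambda_s)\de(\lambda_t) = \de(u(s,t))\de(\lambda_{st})$ reads
$d\cV \cdot \partial\cU = 1$. Finally, $(\de \ot \io)\de(\lambda_s)$ and
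$(\io \ot \de)\de(\lambda_s)$ are multiples of the same unitary
$(g \mapsto \Lambda_{s'})(\lambda_s \ot 1 \ot 1)$. The coefficients are
$\cV(c_0,c_2,c_3)\cV(c_0,c_1,c_2)$ and $\cV(c_0,c_1,c_3)\cV(c_1,c_2,c_3)$,
which gives $\partial\cV = 1$.
\end{proof}

\begin{definition}\label{def.solution}
Let $I$ be a countable set with a map $i \mapsto r_i \in Y$. A \emph{solution
over $I$} is a pair of normalized families $\eta_{ijk} \in L^0(X)$ and
$\te_{ij} \in L^0(X^2)$ such that
\begin{equation}\label{eq.solution}
d\eta = 1 \; , \qquad (\partial\eta)_{ijk} = (d\te)_{ijk} \, \cU(r_i,r_j,r_k) \; ,
\qquad (\partial\te)_{ij} = \cV(r_i,r_j) \; .
\end{equation}
\end{definition}

Finally, let $m$ be a non-atomic Radon measure on a l.c.\ space $E$. The
\emph{Poisson process} of intensity $m$ is a random locally finite subset
$V \subset E$, whose law $\Prob$ is invariant under the homeomorphisms that
preserve $m$. Its restrictions to disjoint sets are independent, and it
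satisfies the Mecke formula
\begin{equation}\label{eq.mecke}
\int \sum_{y \in V} F(y,V \setminus \{y\}) \; d\Prob(V) =
\iint F(y,V) \; dm(y) \, d\Prob(V)
\end{equation}
for positive Borel functions $F$. We refer to \cite{LP}, Chapters 3 and 4.

\section{Strictly outer actions of cocycle bicrossed products on injective
factors}

We fix a matched pair $G_1,G_2 \subset G$ and a cocycle bicrossed product
$(M,\de)$. The equivalence of b) and c) in the next theorem is known
\cite{DQV}.

\begin{theorem}\label{thm.main}
The following are equivalent.
\begin{enumerate}
\item $(M,\de)$ acts strictly outerly on an injective factor.
\item $(\Mh,\deh)$ has an invariant mean.
\item The group $G_2$ is amenable.
\item $(M,\de)$ has a minimal action on an injective factor that leaves
invariant a faithful normal state.
\end{enumerate}
\end{theorem}

The proof uses Lemma \ref{lem.random} below, which provides a canonical random
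solution over every countable set $I \to Y$. We also use the following standard
consequence of the GNS-construction.
\begin{itemize}
\item[$(*)$] Let $\cA \subset N$ be a dense unital $^*$-subalgebra and
$\pi : \cA \to P$ a unital $^*$-homomorphism to a von Neumann algebra. If
$\psi \pi = \om$ for faithful normal states $\om$ on $N$ and $\psi$ on $P$, then
$\pi$ extends to a faithful normal $^*$-homomorphism on $N$.
\end{itemize}

\begin{proof}
The implication a) $\Rightarrow$ b) is Theorem \ref{thm.vaes}.a). Restricting
the mean to $L^\infty(G_2)$ gives b) $\Rightarrow$ c), and d) $\Rightarrow$ a)
holds because minimal actions are strictly outer. We assume that $G_2$ is
amenable and construct a right action as in d).

\smallskip
\emph{Step 1. Configurations.} Take a quasi-invariant Radon measure $\rho$ on
$Y$ and a continuous cocycle $D : G \times Y \to \R$ such that
$\rho(aB) = \int_B e^{D(a,r)} \, d\rho(r)$ for $a \in G$ and $B \subset Y$. Put
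$K = (\R/\Z)^\N$, with its Haar probability measure. The elements
$(r,\kappa) \in Y \times K$ are called \emph{points}, and $r$ is the row of the
point. A \emph{label} of $(r,\kappa)$ is a pair $(n,h) \in \N \times \R$ with
$h \equiv \kappa_n$ modulo $\Z$. We call $n$ the \emph{layer}. Each point has
countably many labels. Let $E$ be the l.c.\ space of labelled points and define
$$a \cdot (r,\kappa,n,h) = \bigl(ar, \, \kappa - D(a,r), \, n, \, h - D(a,r)\bigr)
\; , \qquad
\int F \, dm = \iint \sum_{(n,h)} F(r,\kappa,n,h) \, e^h \; d\kappa \, d\rho(r) \; ,$$
where $D(a,r)$ is subtracted from all coordinates of $\kappa$. The first two
coordinates define an action of $G$ on points. The factor $e^h$ compensates the
Radon-Nikodym derivative of $\rho$, so that $m$ is $G$-invariant.

Fix also a probability measure preserving action of $G$ on $(\Xi,\mu)$ that is
faithful on $L^2(\Xi)$, e.g.\ the Poisson process on $G \times \R$. A
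\emph{rooted configuration} is a tuple $x = (p,V,\xi,\eta,\te)$, where
\begin{itemize}
\item $p$ is a point, called the root, and $\xi \in \Xi^\N$;
\item $V \subset E$ is locally finite, and the points underlying the elements of
$V$ are distinct from each other and from $p$;
\item $(\eta,\te)$ is a solution over the set $I(x)$ that consists of these
points together with $p$.
\end{itemize}
Using a Borel enumeration of $V$, the rooted configurations form a standard
Borel $G$-space $\Ztil$. Let $r(x)$ be the row of the root. For $r \in Y$, we
define a probability measure $\nu_r$ on the fibre over $r$. We choose
independently the $K$-coordinate of $p$ with the Haar measure, $V$ as the
Poisson process of intensity $m$, and $\xi$ with law $\mu^\N$. The points are
then almost surely distinct, and we choose $(\eta,\te)$ with the law of Lemma
\ref{lem.random}. We have $a_*\nu_r = \nu_{ar}$. We equip $\Ztil$ with the
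measure $\int \nu_r \, d\rho(r)$ and write $(Z,\nu)$ for the fibre over $r_o$.
So $G_1$ acts on $Z$ and preserves $\nu$.

\smallskip
\emph{Step 2. A hyperfinite equivalence relation.} Let $\cS$ be the set of pairs
$(x,x')$ such that $I(x) = I(x')$, the data $\xi,\eta,\te$ of $x$ and $x'$ are
the same, and $V \bigtriangleup V'$ is finite. In other words, we may move the
root and change finitely many labels. This is a $G$-invariant countable Borel
equivalence relation.

It is generated by the \emph{exchanges}, in which the root receives a label and
becomes an element $y$ of $V'$, while an element $y'$ of $V$ loses its label and
becomes the root. Indeed, two exchanges change the label of one point. An
exchange is determined by $(y,y',V \setminus \{y'\},\xi,\eta,\te)$. By
\eqref{eq.mecke}, the counting measure on the exchanges, integrated over $x$, is
equivalent to $m \times m \times \Prob \times \mu^\N$ followed by the law of
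$(\eta,\te)$. That law only depends on $I(x)$. So this measure class is
invariant under $y \leftrightarrow y'$, and $\cS$ is nonsingular.

Let $E_k$ be an increasing sequence of compact sets with union $E$, and let
$\cS_k$ consist of the pairs in $\cS$ with $V \setminus E_k = V' \setminus E_k$.
The set $V \cap E_k$ is finite and each point has finitely many labels in $E_k$.
Hence $\cS_k$ has finite classes, and $\cS$ is the increasing union of the
$\cS_k$.

For equivalent $x,x',x''$ with roots $p,p',p''$, we write
$\eta(x,x',x'') = \eta_{pp'p''}$ and $\te(x,x') = \te_{pp'}$. We view $\cU$ and
$\cV$ as functions of configurations through $r$. All these families are
$G$-equivariant and normalized, and they satisfy \eqref{eq.solution}.

\smallskip
\emph{Step 3. An injective von Neumann algebra.} Let $\cG$ be the groupoid over
$Z$ with arrows
$$\ga = (z,s,z') \; , \quad z,z' \in Z \; , \; s \in G_2 \; , \; (z,sz') \in \cS \; ,$$
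and product $(z,s,z')(z',t,z'') = (z,st,z'')$. We write $s(\ga) = s$. The map
$(z,t) \mapsto t^{-1}z$ is an isomorphism of measure classes
$Z \times G_2 \to \Ztil$. It identifies the skew product of $\cG$ by the cocycle
$s$ with $\cS$. In particular, $\cG$ is a countable nonsingular groupoid.

Similarly, for every $n \geq 0$, the map
$$G \times \cG \times G_1^n \to \cS \times X^{n+1} :
(a,\ga,g_1,\ldots,g_n) \mapsto
(az,asz' \, ; \, ac_o, ag_1c_o, \ldots, ag_1 \cdots g_n c_o)$$
is a $G$-equivariant isomorphism of measure classes. So the $G$-invariant
functions on $\cS \times X^{n+1}$ are the functions on $\cG \times G_1^n$. In
homogeneous coordinates $(x,x';c_0,\ldots,c_n)$, we have
$s(\ga) = s_{c_0}(r(x),r(x'))$ and $g_k = g_{r(x)}(c_{k-1},c_k)$. In the same
way, $\eta$ defines a normalized $2$-cocycle on $\cG$.

Let $A$ be the von Neumann algebra of $\cG$ twisted by $\eta$, cf.\ \cite{FM}.
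It has a faithful normal conditional expectation $\cE$ onto $L^\infty(Z)$, and
we put $\om = \nu \circ \cE$. We partition $\cG$ into Borel bisections $B_k$. Let
$w_k \in A$ be the partial isometry of $B_k$, and let $s_k(z)$ be the value of
$s$ on the arrow $(z,s,z') \in B_k$.

We claim that $A$ is injective. Let $(\ell_s)$ be the regular representation of
$G_2$ and view $\ell_{s_k}$ as an element of $L^\infty(Z) \ot \cL(G_2)$. By
$(*)$, the formulas $\delta(F) = F \ot 1$ for $F \in L^\infty(Z)$ and
$\delta(w_k) = \ell_{s_k}(w_k \ot 1)$ define a coaction
$\delta : A \to A \ot \cL(G_2)$. Its crossed product $Q$ is generated by
$L^\infty(Z \times G_2) = L^\infty(\Ztil)$ and the $\delta(w_k)$. These partial
isometries implement $\cS$ and compose according to $\cS$, up to phases in
$L^\infty(\Ztil)$. The finite subrelation $\cS_k$ generates a subalgebra of type
I. So $Q$ is injective. Now $\delta(A)$ is the fixed point algebra of the dual
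action of $G_2$ on $Q$ (\cite{V1}, Theorem 2.7). Since $G_2$ is amenable, $A$ is
injective.

\smallskip
\emph{Step 4. The action.} Let $\cA_n$ be the space of $G$-invariant functions
$f \in L^\infty(\cS \times X^{n+1})$ for which the number of $x'$ with
$f(x,x';\mathbf{c}) \neq 0$ or $f(x',x;\mathbf{c}) \neq 0$ is an essentially
bounded function of $(x,\mathbf{c})$. For a normalized $G$-invariant family
$\chi$ with $d\chi = 1$, we denote by $\cA_n(\chi)$ this space with the
operations
$$(f f')(x,x'') = \sum_{x'} f(x,x') \, f'(x',x'') \, \chi(x,x',x'') \; , \qquad
f^*(x,x') = \overline{f(x',x) \, \chi(x,x',x)} \; ,$$
taken pointwise in $\mathbf{c}$. Then $\cA_0(\eta)$ is a dense $^*$-subalgebra
of $A$.

For $f \in \cA_n$, let $f_k \in L^\infty(Z \times G_1^n)$ be the restriction of
$f$ to $B_k \times G_1^n$, as a function of the first coordinate $z$ of the
arrow. For $n = 1$ and $n = 2$ respectively, define
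$$\Pi_1(f) = \sum_k f_k \, \lambda_{s_k} (w_k \ot 1) \in A \ot M \; , \qquad
\Pi_2(f) = \sum_k f_k \, \Lambda_{s_k} (w_k \ot 1 \ot 1) \in A \ot M \ot M \; .$$
The sums converge strongly$^*$. Indeed, $f$ is a finite sum of functions
supported by bisections of $(\cS \times X^{n+1})/G$, and for those the terms
have orthogonal left supports and orthogonal right supports.

Over an arrow $(z,s,z')$, the operator $\lambda_{s_k}(w_k \ot 1)$ moves
$(z',g')$ to $(z,g)$. This is the relation induced by $\cS$ on
$(\Ztil \times X^2)/G$. Composing two such operators produces the phase
$\eta \cdot u(s,t)$. Therefore, $\Pi_1$ is a $^*$-homomorphism on
$\cA_1\bigl(\eta(c)\,\cU(c,c')\bigr)$. The second equation in
\eqref{eq.solution} says that $d\te \cdot \eta(c) \, \cU(c,c') = \eta(c')$. So
we get a unital $^*$-homomorphism
$$\al : \cA_0(\eta) \to A \ot M : \al(f) = \Pi_1\bigl(\te(c,c') \, f(c')\bigr) \; .$$
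For $F \in L^\infty(Z)$, this gives $\al(F)(z,g) = F(g^{-1}z)$. Only the units
of $\cG$ contribute to $(\om \ot \io)\al(f)$. On the units we have $\te = 1$ and
$\lambda_e = 1$, and $G_1$ preserves $\nu$. Hence
$$(\om \ot \io)\al(f) = \om(f) \, 1 \; .$$
By $(*)$, the map $\al$ extends to a faithful normal $^*$-homomorphism
$A \to A \ot M$.

For $f \in \cA_1$, we claim that
\begin{equation}\label{eq.two}
(\io \ot \de)\Pi_1(f) = \Pi_2\bigl(\cV(c,c',c'') \, f(c,c'')\bigr) \; , \qquad
(\al \ot \io)\Pi_1(f) = \Pi_2\bigl(\te(c,c') \, f(c',c'')\bigr) \; .
\end{equation}
The first formula is \eqref{eq.delta}. For the second, we apply $\al \ot \io$ to
each factor of $f_k \, \lambda_{s_k}(w_k \ot 1)$. The element $\al(w_k)$ is
supported by those $(x,x';c,c')$ for which the arrow $(x,x';c')$ belongs to
$B_k$, where its coefficient is $\te(c,c')$. On this support, with
$s = s_c(r(x),r(x'))$ and $g = g_{r(x)}(c,c')$, the function
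$(\al \ot \io)(f_k)$ equals $f(c',c'')$, while $(\al \ot \io)(\lambda_{s_k})$
equals $\lambda_{s'} = L_s(g)$ in the third leg. As
$\Lambda_s = L_s(\lambda_s \ot 1)$, the formula follows.

Because $\partial\te = \cV$, we get from \eqref{eq.two} that, for
$f \in \cA_0$,
$$(\al \ot \io)\al(f) = \Pi_2\bigl(\te(c,c')\te(c',c'') f(c'')\bigr) =
\Pi_2\bigl(\cV(c,c',c'')\te(c,c'') f(c'')\bigr) = (\io \ot \de)\al(f) \; .$$
So $\al$ is a right action and $\om$ is invariant.

\smallskip
\emph{Step 5. The action is faithful.} Let $M_0 \subset M$ be generated by the
slices of $\al(A)$, so that $\al(A) \subset A \ot M_0$. The slices of
$\al(L^\infty(Z))$ include the coefficients of the representation of $G_1$ on
$L^2(\Xi)$. These separate the points of $G_1$, so that
$L^\infty(G_1) \subset M_0$. Next,
$$(\cE \ot \io)\bigl(\al(w_l)(w_k^* \ot 1)\bigr) = F_{kl} \, \lambda_{s_k}
\in L^\infty(Z) \ot M_0 \; ,$$
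where $F_{kl} \in L^\infty(Z \times G_1)$ and $\sum_l |F_{kl}|^2 = w_kw_k^* \ot 1$.
Multiplying by $\overline{F_{kl}}$ and summing over $l$, we find that
$\lambda_{s(\ga)} \in M_0$ for almost every $\ga \in \cG$. The rows of $V$ almost
surely meet any given non-null subset of $Y$. So the subgroup
$\{s \in G_2 \mid \lambda_s \in M_0\}$ is conull, hence equal to $G_2$. We
conclude that $M_0 = M$.

\smallskip
\emph{Step 6. An irreducible fixed point algebra.} The group $S_\infty$ of
finitary permutations of $\N$ permutes simultaneously the layers, the
coordinates of $K$ and the coordinates of $\Xi^\N$. It does not move rows, so it
carries solutions along. This action on $\Ztil$ commutes with $G$ and preserves
$\nu_r$, $\cS$, $\eta$ and $\te$. We obtain an action of $S_\infty$ on $A$ that
preserves $\om$ and commutes with $\al$.

We claim that this action is ergodic. Let $a \in A$ be invariant. Its Fourier
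coefficients form an invariant square integrable function on $\cG$. To an arrow
that is not a unit, we associate the set of layers that occur in
$V \bigtriangleup V'$. This set is finite and non-empty, and so it has an
infinite orbit under $S_\infty$. Square integrability forces the coefficients to
vanish off the units, i.e.\ $a \in L^\infty(Z)$.

For a finite set $J \subset \N$, let $\cF_J$ be the $\si$-algebra on $Z$
generated by the coordinates in $J$ of $\xi$ and of the root, by the part $V_J$
of $V$ in the layers $J$, and by the restriction of $(\eta,\te)$ to $V_J$
together with the root. These $\si$-algebras generate the Borel $\si$-algebra,
and a permutation $\pi$ maps $\cF_J$ to $\cF_{\pi(J)}$. If $J \cap J' =
\emptyset$, the two sets over which we restrict $(\eta,\te)$ only have the root
in common, and its row $r_o$ is fixed. By Lemma \ref{lem.random}.b), $\cF_J$ and
$\cF_{J'}$ are independent. As in the Hewitt-Savage zero-one law, it follows
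that $a$ is constant. This proves the claim.

Put $N = A \rtimes S_\infty$, which is injective. By $(*)$, the action $\al$
extends to a faithful action on $N$ that fixes $\cL(S_\infty)$ and leaves
invariant the dual state of $\om$. Let $y = \sum_\pi y_\pi u_\pi \in N$ commute
with $\cL(S_\infty)$. Then $\pi \mapsto \om(y_\pi y_\pi^*)$ is summable and
constant on conjugacy classes. All non-trivial classes are infinite, so that
$y = y_e$ is an invariant element of $A$, hence a scalar. Thus $N$ is a factor
and the action on $N$ is minimal.
\end{proof}

We can now show that, for these quantum groups, Theorem \ref{thm.vaes} lists all
the restrictions in the types II and III$_\lambda$, $0 < \lambda \leq 1$.

\begin{theorem}\label{thm.types}
Let $(M,\de)$ be a co-amenable cocycle bicrossed product.
\begin{enumerate}
\item It acts strictly outerly on $\cR_\infty$, leaving invariant a faithful
normal state.
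\item It acts strictly outerly on the injective factor of type III$_\lambda$,
$0 < \lambda < 1$, if and only if $2\pi/\log\lambda \in T(M,\de)$.
\item It acts strictly outerly on the injective factor of type II$_\infty$ if
and only if $(\tau_t)$ is implemented by a one-parameter group of group-like
unitaries.
\item It acts strictly outerly on $\cR$ if and only if $(\tau_t)$ is trivial.
\end{enumerate}
In all cases, the action can be chosen minimal.
\end{theorem}
\begin{proof}
The conditions are necessary by Theorem \ref{thm.vaes}. For the converse, we
adapt the proof of Theorem 3.6 in \cite{V2}.

a) Take a minimal left action on an injective factor $N$ with a faithful normal
invariant state, by Theorem \ref{thm.main}. Tensor it with the trivial action on
$\cR_\infty$, equipped with any faithful normal state. We get a minimal action
$\al$ on $P = N \ot \cR_\infty \cong \cR_\infty$ with an invariant product state.
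Its modular group $(\si_t)$ satisfies $\al\si_t = (\tau_t \ot \si_t)\al$, see
the proof of Proposition 4.3 in \cite{V1}.

b) and c) Let $\Gamma = \R$ or $\Gamma = t_0\Z$ with $t_0 = 2\pi/\log\lambda$.
We are given a continuous representation $(u_t)_{t \in \Gamma}$ by group-like
unitaries with $\tau_t = \Ad u_t$. Realize $C_\Gamma = P \rtimes_\si \Gamma$ in
$P \ot \B(L^2(\Gamma))$, generated by the functions $t \mapsto \si_t(x)$ and the
right translations $\varrho_t$. Let $\cW$ be the function $t \mapsto u_t \ot 1$.
Then $\be(y) = \cW^*(\al \ot \io)(y)\cW$ extends $\al$ and satisfies
$\be(\varrho_t) = u_t \ot \varrho_t$. So $\be$ is a faithful action on
$C_\Gamma$. Because $P$ is injective of type III$_1$, the algebra $C_\Gamma$ is
the injective factor of type II$_\infty$ or III$_\lambda$, respectively.

We have $P \subset C_\Gamma \subset C_\R$. So, to prove that $\be$ is minimal,
it suffices to check that $(P^\al)' \cap C_\R = \C$. The modular group of
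$\cR_\infty$ is strictly outer \cite{CT}. By \eqref{eq.outer}, an element
$y \in C_\R$ that commutes with $\cR_\infty \subset P^\al$ belongs to
$N \ot 1 \ot L^\infty(\R)$. It is therefore fixed by the dual action, and
belongs to $P$. If $y$ commutes with all of $P^\al$, it is a scalar.

d) Take $\Gamma = \R$ and $u_t = 1$, and write $C = C_\R$. The $\varrho_t$ belong
to $C^\be$. Since $(\si_t)$ is the modular group of a state, the trace of $C$ is
semifinite on the algebra they generate. Take a non-zero finite projection $q$
in this algebra. Then $qCq \cong \cR$, the action $\be$ restricts to $qCq$, and
$qC^\be q$ is irreducible in $qCq$. As $C^\be$ is a factor, $C^\be (qCq) C^\be$
spans a dense subspace of $C$. So the slices of $\be(qCq)$ still generate $M$,
and the restricted action is minimal.
\end{proof}

\begin{corollary}
A cocycle bicrossed product acts strictly outerly on the hyperfinite II$_1$
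factor if and only if it is co-amenable and its scaling group is trivial.
\end{corollary}

\begin{remark}
The scaling group is implemented by an explicit function of the modular
functions of $G$, $G_1$ and $G_2$, see \cite{VV}, Proposition 4.16. It is trivial
when the three groups are unimodular, in which case the only condition is the
amenability of $G_2$. In particular, every discrete Kac algebra that is a
cocycle bicrossed product acts strictly outerly on $\cR$. Unlike in Theorem 8.2
of \cite{V2}, no faithful corepresentation in $\cR$ is required.
\end{remark}

\section{A technical lemma}

It remains to construct the random solutions used in the proof of Theorem
\ref{thm.main}. The group $L^0(X)$ has no Haar measure in general. We use a
random partition of $X$ to reduce it to a compact group.

\begin{lemma}\label{lem.random}
To every countable set $I$ with a map $r : I \to Y$, one can associate a
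probability measure $\Prob_{I,r}$ on the solutions over $I$, depending in a
Borel way on $r$, such that the following hold.
\begin{enumerate}
\item The assignment is compatible with bijections of $I$, and
$a_*\Prob_{I,r} = \Prob_{I,ar}$ for all $a \in G$.
\item If $I_1,I_2 \subset I$ have at most one element in common, the
restrictions of the solution to $I_1$ and $I_2$ are independent, with laws
$\Prob_{I_1,r}$ and $\Prob_{I_2,r}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We first fix two rows $r,r'$ and construct a random $\te \in L^0(X^2)$ with
$\partial\te = \cV(r,r')$. Because $\partial\cV = 1$, there is such a function
$\te^0$, and all the others are of the form $\te^0 \, \partial b$ with
$b \in L^0(X)$.

Identify $X$ with the coset $r \subset G$ through $c \mapsto \langle r,c\rangle$.
The left Haar measure of $G_1$ gives a well-defined measure on $r$. Fix once and
for all a relatively compact open neighbourhood $O$ of $e$ in $G_1$. Take a
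Poisson process on $r \times [0,\infty)$, the second coordinate being time. To
$y \in r$, we associate the earliest element of the process in
$yO \times [0,\infty)$. Almost surely, this is defined for almost every $y$. The
non-null fibres of this map form a countable partition $(C_n)$ of $X$, up to a
null set, into sets of finite measure. Choose independently $c_n \in C_n$ with
the normalized measure of $C_n$, and $\zeta_n \in \T$ with the Haar measure. Put
$$b(c) = \zeta_n \, \te^0(c_n,c)^{-1} \quad\text{for}\;\; c \in C_n \; ,
\qquad\text{and}\qquad \te = \te^0 \, \partial b \; .$$
Replacing $\te^0$ by $\te^0 \, \partial b_0$ has the same effect on $\te$ as
replacing $\zeta_n$ by $\zeta_n b_0(c_n)$. So the law $Q_{r,r'}$ of $\te$ does
not depend on $\te^0$. Left translation by $a \in G$ preserves all the other
ingredients of the construction. Hence $a_*Q_{r,r'} = Q_{ar,ar'}$.

Now let $I$ be given. Put $\te_{ii} = 1$ and choose the $\te_{ij}$, $i \neq j$,
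independently with laws $Q_{r_i,r_j}$. By Lemma \ref{lem.kac},
$$\partial(d\te \cdot \cU) = d\cV \cdot \partial\cU = 1 \; .$$
So there is a normalized family $\eta^0$ with $\partial\eta^0 = d\te \cdot \cU$.
Because $\partial d\eta^0 = d\cU = 1$, the family $d\eta^0$ consists of
constants. It is a normalized $3$-cocycle on $I$, and so the coboundary of a
normalized constant family. Dividing $\eta^0$ by that family, we get an $\eta$
such that $(\eta,\te)$ is a solution. For given $\te$, the possible $\eta$ form
a torsor under the compact group $Z^2(I)$ of normalized $\T$-valued $2$-cocycles
on $I$. We choose $\eta$ with the invariant probability measure of this torsor.
This defines $\Prob_{I,r}$, and a) is clear.

The primitives $\te^0$ and $\eta^0$ can be obtained by evaluating the first
column variable at an auxiliary random column, and the constant family by
evaluating the first index at a fixed element of $I$. The Haar measure of
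$Z^2(I)$ is the image under $d$ of the Haar measure on the normalized
$1$-cochains. So $\Prob_{I,r}$ depends in a Borel way on $r$.

To prove b), observe that the restrictions of $\te$ to $I_1$ and $I_2$ are
independent and have the right laws. Normalized $1$-cochains on $I_1$ and on
$I_2$ have a common extension to $I$, and every element of $Z^2(I_k)$ is the
coboundary of a normalized $1$-cochain. So the restriction map
$Z^2(I) \to Z^2(I_1) \times Z^2(I_2)$ is surjective and preserves the Haar
measure. Thus, given $\te$, the restrictions of $\eta$ are independent and
uniformly distributed on their torsors. The torsor over $I_k$ only depends on
the restriction of $\te$ to $I_k$, which completes the proof.
\end{proof}

\section{Strictly outer kernels of locally compact groups on the hyperfinite
II$_1$ factor}

In this section, $G$ is an arbitrary l.c.\ group and $H^3(G,\T)$ is its Borel
cohomology \cite{M}.

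\begin{definition}
A \emph{$G$-kernel} on a factor $N$ is a homomorphism $G \to \Out N$ that has a
Borel lift $\al : G \to \Aut N$. One can then choose a Borel family of unitaries
$u(g,h) \in N$ and define a Borel $3$-cocycle $\om$ by
$$\al_g\al_h = \Ad u(g,h) \, \al_{gh} \; , \qquad
\al_g(u(h,k)) \, u(g,hk) = \om(g,h,k) \, u(g,h) \, u(gh,k) \; .$$
The class of $\om$ is the \emph{obstruction} of the kernel, see \cite{Su}.
Define $\al : N \to L^\infty(G) \ot N$ by $\al(x)(g) = \al_g^{-1}(x)$. We call
the kernel \emph{strictly outer} if
$$\al(N)' \cap \bigl(\B(L^2(G)) \ot N\bigr) = L^\infty(G) \ot 1 \; .$$
\end{definition}

Changing the lift conjugates $\al(N)$ by a unitary in $L^\infty(G) \ot N$, so
that this condition only depends on the kernel. For an action, it is condition
\eqref{eq.outer}.

\begin{theorem}\label{thm.kernel}
Let $G$ be a l.c.\ group. Every class in $H^3(G,\T)$ is the obstruction of an
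injective, strictly outer $G$-kernel on $\cR$.
\end{theorem}
\begin{proof}
Represent the class by a Borel cocycle $\om$ that equals $1$ when one of its
arguments is $e$. We also write $\om$ for the left invariant function
$\om(x_0^{-1}x_1,x_1^{-1}x_2,x_2^{-1}x_3)$ on $G^4$, and for its pull-back to any
set mapping to $G$. Then $d\om = 1$.

Let $V$ be the Poisson process on $G \times \R$, for the product of the left
Haar measure and the Lebesgue measure. The functions $\eta : V^3 \to \T$ with
$d\eta = \om$ form a non-empty torsor under the compact group of $2$-cocycles on
$V$. Choose $\eta$ with the invariant probability measure, and let $\Omega$ be
the probability space of the pairs $(V,\eta)$. The group
$\tilde{G} = G \times \Z$ acts on $\Omega$ by translations and preserves the
measure. Let $z$ be the generator of $\Z$.

As in the proof of Lemma \ref{lem.random}, the restrictions of $(V,\eta)$ to two
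disjoint time intervals are independent. The restrictions to bounded intervals
generate the $\si$-algebra. So $z$ is a mixing transformation of the non-atomic
space $\Omega$, and
$$L^\infty(\Omega) \rtimes \Z \cong \cR \; .$$
We denote by $U$ the unitary that implements $z$.

Fix a relatively compact open neighbourhood $O$ of $e$ in $G$. For
$x = (g,n) \in \tilde{G}$, let $px$ be the earliest element of $V$ in
$gO \times [n,\infty)$. For every $x$, it is almost surely defined. For
$x_0,x_1,x_2 \in \tilde{G}$, put
$$c(x_0,x_1,x_2) = \eta(px_0,px_1,px_2) \;
\frac{\om(px_0,x_0,x_1,x_2) \; \om(px_0,px_1,px_2,x_2)}{\om(px_0,px_1,x_1,x_2)}
\; \in L^0(\Omega) \; .$$
The fraction is the usual prism homotopy between $p$ and the identity, applied
to the cocycle $\om$. So its coboundary is $\om / p^*\om$, while the first
factor has coboundary $p^*\om$. Hence $dc = \om$. The map
$c : \tilde{G}^3 \to L^0(\Omega)$ is Borel and $\tilde{G}$-equivariant. Writing
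$c(x,y) = c(e,x,xy)$, we obtain
\begin{equation}\label{eq.trivial}
x \cdot c(y,w) \; c(x,yw) = \om(x,y,w) \; c(x,y) \; c(xy,w)
\quad\text{for all}\;\; x,y,w \in \tilde{G} \; .
\end{equation}

Define $b(g) = c(g,z) \, c(z,g)^{-1}$ for $g \in G$. The cocycle $\om$ equals $1$
at $(z,g,h)$, $(g,z,h)$ and $(g,h,z)$. Multiplying \eqref{eq.trivial} at the
first and the third of these triples and dividing by \eqref{eq.trivial} at the
second, we get
\begin{equation}\label{eq.b}
b(g) \; \bigl(g \cdot b(h)\bigr) = b(gh) \; c(g,h) \;
\bigl(z \cdot c(g,h)\bigr)^{-1} \; .
\end{equation}
Since $G$ commutes with $z$ and preserves the measure, we can define a Borel
family of automorphisms of $\cR$ by
$$\al_g(F) = g \cdot F \quad\text{for}\;\; F \in L^\infty(\Omega)
\qquad\text{and}\qquad \al_g(U) = b(g) \, U \; .$$
The automorphisms $\al_g\al_h$ and $\Ad c(g,h) \, \al_{gh}$ agree on
$L^\infty(\Omega)$, and by \eqref{eq.b} they agree on $U$. By
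\eqref{eq.trivial}, we have found a $G$-kernel with obstruction $[\om]$.

Finally, let $\ga$ be a strictly outer action of $G$ on $\cR$ (\cite{V2},
Corollary 5.2) and put $\be_g = \al_g \ot \ga_g$ on $\cR \ot \cR \cong \cR$. The
obstruction is unchanged, and $\be_g$ is outer for $g \neq e$ because $\ga_g$
is. By \eqref{eq.outer}, an element of $\B(L^2(G)) \ot \cR \ot \cR$ that commutes
with $\be(1 \ot \cR)$ is a function $y \in L^\infty(G) \ot \cR \ot 1$. If it
also commutes with $\be(\cR \ot 1)$, then $y(g)$ commutes with
$\al_g^{-1}(\cR) = \cR$ for almost every $g$. So $y \in L^\infty(G) \ot 1$, and
$\be$ is strictly outer.
\end{proof}

\begin{corollary}
Let $N$ be a factor with $N \cong N \ot \cR$ and let $G$ be a l.c.\ group. Every
class in $H^3(G,\T)$ is the obstruction of an injective, strictly outer
$G$-kernel on $N$.
\end{corollary}
\begin{proof}
Tensor the kernel of Theorem \ref{thm.kernel} with the trivial action on $N$.
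\end{proof}

\end{document}
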